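\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\inte}{int}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}

\title[Nielsen realization for negatively curved 4-manifolds]{Two-torsion and Nielsen realization for negatively curved 4-manifolds}
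\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the smooth and topological mapping class groups of every closed orientable negatively curved 4-manifold, and of the 4-torus, contain infinitely many independent homotopically trivial elements of order two. Consequently, Nielsen realization fails for all of these manifolds in both categories. The elements are detected by a congruence for the orbits of period two in a family of self-maps.
\end{abstract}

\maketitle

\section{Introduction}

For a compact smooth manifold $M$, we write $\Diff(M,\partial)$ and $\Homeo(M,\partial)$ for the groups of diffeomorphisms and homeomorphisms supported in the interior. We drop $\partial$ when $M$ is closed. A finite subgroup of $\pi_0\Diff(M)$ or $\pi_0\Homeo(M)$ is \emph{realizable} if it is the isomorphic image of a subgroup of $\Diff(M)$ or $\Homeo(M)$, respectively. The Nielsen realization problem for $M$ asks whether every finite subgroup is realizable.

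For closed hyperbolic manifolds, the answer is positive in dimension $2$ by Kerckhoff \cite{Ker}, and in dimension $3$ by Mostow rigidity and Gabai--Meyerhoff--Thurston \cite{GMT}. In high dimensions it is negative, owing to the next theorem. We write $\bZ_2^\infty$ for a countably infinite direct sum of groups of order two.

\begin{Theorem}[\cite{Hat,HS,FJ}]\label{thm_high}
If $M$ is a torus of dimension at least $6$ or a closed orientable hyperbolic manifold of dimension at least $11$, then the kernel of $\pi_0\Homeo(M)\to\Out(\pi_1M)$ contains $\bZ_2^\infty$.
\end{Theorem}

The proofs use pseudo-isotopy theory in the stable range and do not apply to $4$--manifolds. In this paper, we obtain the same conclusion in dimension $4$ by a different method.

\begin{Theorem}\label{thm_main}
Suppose $M=M_1\times\dots\times M_q$ is a closed connected orientable $4$--manifold, where $q\ge1$ and each $M_i$ is either a circle or a Riemannian manifold of negative sectional curvature. Then $\pi_0\Diff(M)$ has a subgroup $\mathcal A\cong\bZ_2^\infty$ that maps injectively to $\pi_0\Homeo(M)$ and whose elements are homotopic to the identity.
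\end{Theorem}

\begin{Corollary}\label{cor_main}
For every $M$ as in Theorem \ref{thm_main}, both $\pi_0\Diff(M)$ and $\pi_0\Homeo(M)$ have non-realizable finite subgroups, and neither is virtually torsion-free. If no $M_i$ is a circle, then no non-trivial element of $\mathcal A$ is topologically isotopic to a homeomorphism of finite order.
\end{Corollary}

\begin{Example}
The case $q=1$ includes all closed orientable real and complex hyperbolic $4$--manifolds. The other cases include $T^4$, the products of two closed orientable surfaces of positive genus, and $S^1\times Y$ with $Y$ closed, orientable and hyperbolic.
\end{Example}

\begin{remark}
There is a variant of the Nielsen problem for finite subgroups of $\Out(\pi_1M)$. It has a positive answer for hyperbolic manifolds, and our results do not concern it.
\end{remark}

The group $\mathcal A$ is supported in a tubular neighborhood of one circle. The corresponding local statement is as follows.

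\begin{Theorem}\label{thm_local}
The group $\pi_0\Diff(S^1\times D^3,\partial)$ contains a copy of $\bZ_2^\infty$ that maps injectively to $\pi_0\Homeo(S^1\times D^3,\partial)$.
\end{Theorem}

Budney--Gabai \cite{BG19} and Watanabe \cite{Wat} showed that $\pi_0\Diff(S^1\times D^3,\partial)$ has infinite rank. Free abelian groups of infinite rank were later found in the topological mapping class groups of $S^1\times D^3$ and of hyperbolic $4$--manifolds by Budney--Gabai \cite{BG25}, of negatively curved $4$--manifolds by Niu \cite{Niu}, and of $S^1\times Y$ with $\pi_1Y$ infinite by Lin--Xie--Zhang \cite{LXZ26}. These results concern elements of infinite order. In $\pi_0\Diff(S^4)$, Gay--Hartman \cite{GH} showed that the twists along half-unknotted Montesinos twins generate a group of order at most two, whose non-triviality was announced in \cite{GGH}. Kang--Park--Taniguchi \cite{KPT} detected another element of order two by gauge theory. These classes on $S^4$ are topologically trivial. Nielsen realization was known to fail for various other $4$--manifolds, such as certain nilmanifolds \cite{RS} and, smoothly, the $K3$ surface \cite{BK,FL}; see also \cite{Kon,AB}.

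Our diffeomorphisms $\phi_k$ are barbell diffeomorphisms in the sense of \cite{BG19}. The barbell is placed so that a rotation of $S^1\times D^3$ exchanges its cuffs, which forces $\phi_k^2$ to be isotopic to the identity (Section \ref{sec_barbell}). The difficulty is to show that $\phi_k$ itself is not, and the argument goes as follows. Conjugating a path of translations of $\bR^4$ by the lift of $\phi_k$ gives a path of maps without periodic points. An isotopy from $\phi_k$ to the identity would allow us to extend this path to a $2$--sphere of fixed point free maps whose orbits of period two are completely known (Section \ref{sec_sphere}). Section \ref{sec_parity} shows that no such sphere exists. The obstruction comes from comparing two facts: a generator of the third stable stem is the transfer of a framed $\mathbb{RP}^3$, and it does not desuspend to $\pi_6(S^3)$. Section \ref{sec_closed} treats closed manifolds by the covering argument of \cite{FJ,BG25,Niu}.

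All maps below are continuous, and they are not assumed to be smooth or invertible unless we say so.

\section{The diffeomorphisms $\phi_k$}\label{sec_barbell}

This section constructs $\phi_k$ for every integer $k\ge1$ and shows that its square is isotopic to the identity.

\subsection{Notation}\label{subsec_notation}
Let $(h,n_1,n_2,n_3)$ be the coordinates on $\bR^4$. We call $h$ the \emph{height}. Let $e=(1,0,0,0)$, let $T_r$ be the translation by $re$, and put $T=T_k$.

Fix a discrete subgroup $\Lambda=\bZ e\oplus\Lambda'$ of $\bR^4$, where $\Lambda'\subset\{h=0\}$ has no non-zero vector of length at most $10$. Let $N=\bR^4/\Lambda$. If $B\subset\bR^3$ is the closed ball of radius $4$ about the origin, then the image $V$ of $\bR\times B$ in $N$ is a copy of $S^1\times D^3$. For Theorem \ref{thm_local} one may take $\Lambda'=0$.

A self-map of $\bR^4$ is \emph{equivariant} if it commutes with the translations in $\Lambda$. Suppose a map $c$ is the identity outside a compact set $K$ that is disjoint from its other $\Lambda$--translates. We then write $\bar c$ for the equivariant map that equals $c$ on $K$ and the identity outside $K+\Lambda$.

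\subsection{The barbell map}
Let $\Delta=[-5,5]\times D^2$, with coordinates $(\chi,z_1,z_2)$. Let $B_\pm\subset\Delta$ be the closed ball of radius $1/4$ about $o_\pm=(\pm4,0,0)$. Put
\[
D=[-1,1]\times\Delta,\qquad U_\pm=[-1,1]\times B_\pm,\qquad S=\inte(D)\setminus(U_+\cup U_-),
\]
and let $s$ be the first coordinate of $D$. The closure $\cB$ of $S$ is the barbell. It is simply connected and has connected boundary.

The space $\mathcal E$ of orientation-preserving embeddings $\iota:B_-\sqcup B_+\to\inte(\Delta)$ is homotopy equivalent to $S^2\times\SO(3)^2$, where the $S^2$ factor records the direction of $\iota(o_-)-\iota(o_+)$. Isotopy extension gives a homomorphism
\begin{equation}\label{eq_push}
\bZ\cong\pi_2\mathcal E\to\pi_1\Diff\big(\Delta\setminus\inte(B_-\cup B_+),\partial\big)\to\pi_0\Diff(\cB,\partial).
\end{equation}
The barbell map $\beta$ of \cite{BG19} represents the image of a generator. Explicitly, there is a family $H_{s,u}\in\Diff(\Delta,\partial)$, with $(s,u)\in[-1,1]\times[0,1]$, that fixes $B_+$ and moves $B_-$ by translations along a sphere of degree one around $B_+$. It is the identity for $u=0$ and for $s$ near $\pm1$, and $H_{s,1}$ is the identity near $B_-\cup B_+$. We set $\beta(s,x)=(s,H_{s,1}(x))$. This is a diffeomorphism of $D$ with compact support in $S$.

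Let $\rho_0$ denote the involution $(\chi,z_1,z_2)\mapsto(-\chi,-z_1,z_2)$ of $\Delta$, and also its product with the identity of $[-1,1]$.

\begin{Lemma}\label{lem_symmetry}
The maps $\rho_0\beta\rho_0^{-1}$ and $\beta^{-1}$ are isotopic in $\Diff(\cB,\partial)$.
\end{Lemma}
\begin{proof}
The maps in \eqref{eq_push} commute with conjugation by $\rho_0$. Since $\rho_0$ exchanges $o_+$ and $o_-$, this conjugation acts on the direction of $\iota(o_-)-\iota(o_+)$ by $-\rho_0$, which has degree $-1$ on $S^2$.
\end{proof}

Define two rectangles in $D$ by
\[
F_\pm=[-1,1]\times\{(\pm4,0,z_2)\mid 1/8\le z_2\le1\}.
\]
Let $\ell\subset U_+$ be the edge $z_2=1/8$ of $F_+$.

\begin{Lemma}\label{lem_alpha}
There is a homotopy $\alpha_u:D\to D$ from $\alpha_0=\beta^{-1}$ to $\alpha_1=\id$ with the following properties.
\begin{enumerate}
\item Each $\alpha_u$ is the identity outside $S$ and maps $S$ into $\inte(D)$.
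\item $\alpha_u(F_+\cap S)$ is disjoint from $U_+$, and $\alpha_u(F_-\cap S)$ is disjoint from $U_-$.
\item The restricted homotopy $[0,1]\times F_-\to D$ has intersection number $\pm1$ with $\ell$.
\end{enumerate}
\end{Lemma}
\begin{proof}
For $i,j\in\{+,-\}$, we compute the linking number of the cycle $\beta(F_i)-F_i$ with $[-1,1]\times\{o_j\}$. The vector $H_{s,u}(x)-H_{s,u}(o_j)$ is non-zero for all $(s,x)\in F_i$ and all $u$. Up to sign, the linking number is therefore the difference of the degrees of its direction, as a function of $(s,u)$, along the edges $z_2=1/8$ and $z_2=1$. Along $z_2=1$ the vector stays in a half-space, so the degree is zero. Along $z_2=1/8$ it is constant if $i=j$, and has degree $\pm1$ otherwise. Thus the linking number is $0$ for $i=j$ and $\pm1$ for $i\ne j$. Applying $\beta^{-1}$ gives the same conclusion for $F_i-\beta^{-1}(F_i)$.

Since $\inte(D)\setminus U_i\simeq S^2$, there is a homotopy from $\beta^{-1}|_{F_i}$ to the inclusion, supported in a compact disk in $F_i\cap S$, that keeps this disk in $\inte(D)\setminus U_i$. As $\inte(D)$ is convex, these two homotopies extend to a homotopy satisfying (1). The linking number for $(i,j)=(-,+)$ gives (3).
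\end{proof}

\subsection{A symmetric embedding}
Let $\epsilon=1/100$ and $\rho(h,n_1,n_2,n_3)=(h,-n_1,-n_2,n_3)$. We will place the two ends of $D$ at height $0$ and its middle at height $-k$, so that the middle of $TD$ passes through both $U_+$ and $U_-$.

\begin{Lemma}\label{lem_embedding}
For small $\delta\in(0,\epsilon/100)$, there is a smooth embedding $j:D\to\bR\times\inte(B)$ with $j\rho_0=\rho j$ and
\begin{equation}\label{eq_j}
j(s,\chi,z_1,z_2)=
\begin{cases}
(-k+\delta z_2,\ \chi,\ \delta z_1,\ \delta s)&\text{if }|\chi|\le2,\\
(\epsilon z_2,\ -\tfrac32+\epsilon s,\ \epsilon(\chi-4),\ \epsilon z_1)&\text{if }\chi\ge3,
\end{cases}
\end{equation}
such that the following hold when $D$ is identified with its image.
\begin{enumerate}
\item On $D$ we have $-k-\epsilon\le h\le\epsilon$ and $|n_1|<5/2$.
\item For $\omega\in\Lambda\setminus\{0,\pm ke\}$, the sets $D$ and $D+\omega$ are disjoint. The set $D\cap TD$ consists of two disjoint convex sets $C_+$ and $C_-$, where
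\[
C_\pm\subset(U_\pm\setminus\cB)\cap T\big(\{1<\mp\chi<2\}\big)\cap\{|h|\le\delta\}.
\]
\item The rectangle $\{\epsilon/8\le h\le\epsilon,\ |n_1|\le3,\ n_2=n_3=0\}$ meets $D+\Lambda$ exactly in $F_+\cup F_-$.
\item The box $\{-\delta\le h\le\epsilon/8,\ |n_1|\le3,\ |n_2|\le\delta,\ |n_3|\le\delta\}$ is disjoint from $S$.
\item A point of $D$ with $h\ge-1/4$ has $|n_1|<2$. A point of $D$ with $h\le-k+1/4$ and $\pm\chi\ge2$ has $\pm n_1\ge2$.
\end{enumerate}
\end{Lemma}
\begin{proof}
By symmetry, it remains to define $j$ for $2\le\chi\le3$. Choose an arc in $\{n_3=0\}$ from $(-k,2,0,0)$ to $(0,-3/2,-\epsilon,0)$ that smoothly continues the image of the $\chi$--axis at both endpoints. We require its projection to the $(n_1,n_2)$--plane to be embedded. The interior of the projected arc should lie in $\{-1<n_2<0,\ -2<n_1<5/2\}$, avoid the projection of $j(\{|\chi|\ge3\})$, and cross the line $n_1=2$ once. The height along the arc should be non-decreasing, constant near the endpoints, and equal to $-k/2$ at that crossing.

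The two formulas in \eqref{eq_j} have Jacobians of the same sign. Hence they extend over $\{2\le\chi\le3\}$ as a tube around the arc. We take the tube to have thickness $O(\delta)$, except near its final point, where it widens to meet $j(\{\chi\ge3\})$.

For small $\delta$, two points of $D$ on one vertical line have heights differing by less than $1$, unless one has $|\chi|\le2$ and the other has $|\chi|\ge3$. Moreover, the tubes meet $\{|n_2|,|n_3|\le\delta\}$ only at heights within $2\delta$ of $-k$. Properties (2)--(4) therefore follow from \eqref{eq_j}. Properties (1) and (5) follow from the choice of the arc.
\end{proof}

We keep this identification, regard $\chi$ as a function on $D\subset\bR^4$, and extend self-maps of $D$ that fix $\partial D$ by the identity. By (2), each of the sets
\[
\cB,\qquad D^\pm=\{\pm\chi\ge0\},\qquad D^{\rm low}=D\cap\{h\le-k+1/4\}
\]
is disjoint from its other $\Lambda$--translates. The set
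\[
L=\{|\chi|\le1\}\subset D^{\rm low}
\]
is disjoint from $D+\omega$ for every non-zero $\omega\in\Lambda$.

\begin{Definition}
Let $\phi_k\in\Diff(V,\partial)$ be the diffeomorphism induced by $\bar\beta$.
\end{Definition}

\begin{Lemma}\label{lem_order}
The square of $\phi_k$ is trivial in $\pi_0\Diff(V,\partial)$, and $\phi_k$ is homotopic to the identity relative to $\partial V$.
\end{Lemma}
\begin{proof}
Rotations of $B$ connect $\rho$ to the identity, so $\phi_k$ is isotopic to $\rho\phi_k\rho^{-1}$ in $\Diff(V,\partial)$. The latter is isotopic to $\phi_k^{-1}$ by Lemma \ref{lem_symmetry}. The linear homotopy from $\bar\beta$ to $\id$ in $\bR\times B$ proves the second assertion.
\end{proof}

\section{Orbits of period two in families}\label{sec_parity}

The goal of this section is Proposition \ref{prop_parity}, a congruence for $2$--spheres of fixed point free maps. It is independent of the barbell construction.

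\subsection{Admissible families}\label{subsec_admissible}
Since $N$ need not be compact, we impose a condition at infinity. Fix finitely many pairs $(h_i,d_i)$, where $h_i:\bR^4\to\bR$ is linear with $h_i(e)=1$, the function $d_i:N\to[0,\infty)$ is Lipschitz, and $\sum_id_i$ is proper. When $\Lambda'=0$, the single pair $(h,|(n_1,n_2,n_3)|)$ will do.

\begin{Definition}
A family of equivariant maps $g_p$, parametrized by a compact space, is \emph{admissible} if there is a constant $C$ such that for all $p$, $x$ and $i$,
\[
|g_p(x)-x|\le C,\qquad\text{and}\qquad h_i(g_p(x)-x)>0\ \text{ whenever }\ d_i(x)\ge C.
\]
\end{Definition}

Compositions and convex combinations of admissible families are admissible. In particular, the solutions $(p,x,\sigma)$ of $g_p^2(x)-x+\sigma e=0$ with $\sigma\ge0$ form a compact set modulo $\Lambda$.

\subsection{The invariant $\mu$}
Let $Y$ be an open subset of a quotient of $\bR^{l+3}$ by a discrete group of translations, with its standard framing. Suppose $\Psi:Y\to\bR^l$ has compact zero set, and $v:Y\to\bR^4$ does not vanish on that set. A close smooth approximation of $\Psi$ transverse to $0$ cuts out a closed stably framed $3$--manifold $Z$, which has a class $[Z]\in\pi_3^s\cong\bZ/24$. Define
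\[
\mu(\Psi)=[Z]+\deg\big(v/|v|:Z\to S^3\big)\pmod 2.
\]
The map $v$ will be clear from the context. This number depends only on the framed bordism class of $Z\to S^3$. It is unchanged by shrinking $Y$ around the zero set and by linear changes of coordinates.

It is also unchanged by \emph{eliminating a variable}, that is, by replacing a map of the form $(\theta-u(z),F(z,\theta))$ with $F(z,u(z))$ and substituting $\theta=u(z)$ in $v$. Indeed, after smoothing, the two zero sets are identified by the graph of $u$, and scaling $du$ to zero gives a homotopy between their stable framings. This is the mechanism behind the commutativity of Dold's fixed point index \cite{Dold}.

We will use three classical facts. The group $\pi_6(S^3)$ has order $12$ \cite{Toda}. The sphere $S^3$ with its left-invariant framing generates $\pi_3^s$. The reduced stable homotopy group $\pi_3^s(\mathbb{RP}^\infty)$ is cyclic of order $8$ \cite{Liu}. The first lemma below is a form of the Kahn--Priddy theorem \cite{KP} in degree three.

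\begin{Lemma}\label{lem_transfer}
Let $Z$ be a double cover of a closed stably framed $3$--manifold $Z'$, with the pulled-back framing and deck transformation $\tau$. If $v:Z\to S^3$ satisfies $v\tau=-v$, then $[Z]\equiv\deg v\pmod2$.
\end{Lemma}
\begin{proof}
The induced map $Z'\to\mathbb{RP}^3$ classifies the cover. Hence $\deg v\equiv w^3[Z']$, where $w\in H^1(Z';\bZ/2)$ is the class of the cover. Both $[Z]\bmod2$ and $w^3[Z']$ are homomorphisms on
\[
\Omega_3^{\rm fr}(\mathbb{RP}^\infty)=\pi_3^s\oplus\pi_3^s(\mathbb{RP}^\infty).
\]
They vanish on trivial covers, so they factor through the cyclic second summand. Both are non-zero on $S^3\to\SO(3)$ with the left-invariant framing. Therefore they agree.
\end{proof}

\begin{Lemma}\label{lem_even}
If $J\subset\bR^2\times N$ is a closed normally framed $3$--manifold, then $[J]$ is even.
\end{Lemma}
\begin{proof}
The manifold $N$ is a product of lines and circles. We embed $\bR^2\times N$ in $\bR^6$ by applying the map $\bR\times S^1\to\bC$, $(t,\theta)\mapsto\exp(t+i\theta)$, once for each circle. Each step changes the ambient framing by a map to $\bC^*\subset\GL_6(\bR)$. On $J$, this map is homotopic to one that is constant outside a collar of a closed surface $\Sigma$. So $[J]$ changes by the product of $[\Sigma]\in\pi_2^s$ with the generator of $\pi_1^s$. Such a product has order at most two and is even in $\bZ/24$. Finally, a normally framed $3$--manifold in $\bR^6$ represents the image of an element of $\pi_6(S^3)$. Its order divides $12$, so it is even as well.
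\end{proof}

\subsection{The congruence}
We consider families that factor through an interval near their orbits of period two. A subscript $p$ denotes restriction to the parameter $p$.

\begin{Proposition}\label{prop_parity}
Let $\{g_p\}_{p\in S^2}$ be an admissible family of maps without fixed points. Let $Q\subset S^2$ be a closed disk, and assume $g_{p_0}=T$ for some $p_0\notin Q$. Suppose we are given an open set $O\subset\inte(Q)\times\bR^4$ that is disjoint from its other $\Lambda$--translates, and maps
\[
X:O\to(-1,1),\qquad\Gamma:Q\times\bR\to\bR^4.
\]
Put $A=\{(p,\theta)\mid\Gamma_p(\theta)\in O_p\}$ and $m_p(\theta)=X_p(\Gamma_p(\theta))$ for $(p,\theta)\in A$. Assume the following.
\begin{enumerate}
\item We have $g_p=\Gamma_p\circ X_p$ on $O_p$, and every orbit of period two of $g_p$ has a $\Lambda$--translate contained in $O_p$.
\item $A=A_+\sqcup A_-$, where $1/4\le\pm\theta\le3/4$ and $\pm m\le0$ on $A_\pm$.
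\item The map $m:A\to(-1,1)$ is proper.
\end{enumerate}
Then, on the $4$--manifold $W=\{(p,a,b)\mid(p,a)\in A_+,\ (p,b)\in A_-\}$, the map $\Gamma_p(b)-\Gamma_p(a)$ has compact zero set, and its algebraic number of zeros is even.
\end{Proposition}

The proof occupies the rest of this section. We often omit $p$. Let $\Lambda$ act diagonally on $\bR^8=\bR^4\times\bR^4$, let $\tau(x,y)=(y,x)$, and take $v(x,y)=y-x$. Orbits of period two correspond to zeros of the $\tau$--equivariant map
\begin{equation}\label{eq_fuller}
\bR^8/\Lambda\to\bR^8,\qquad(x,y)\mapsto\big(y-g(x),\ x-g(y)\big).
\end{equation}
This is Fuller's construction; see \cite{KW}. We will remove these zeros in two ways and compare the results.

Let $P$ be the set of $(p,x,y)$ with $x,y\in O_p$ and $X(x)<X(y)$. Then $P$ and $\tau P$ embed as disjoint open subsets of $S^2\times\bR^8/\Lambda$. Their union contains all zeros of \eqref{eq_fuller}, because a zero with $X(x)=X(y)$ would be a fixed point. For $\lambda\in\bR$, put $\lambda_\pm=\max(\pm\lambda,0)$, and define $\Xi:P\times\bR\to\bR^8$ by
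\[
\Xi_\lambda(x,y)=\big(y-\Gamma(X(x)-\lambda_-),\ x-\Gamma(X(y)+\lambda_+)\big).
\]
The map $\Xi_0$ is the restriction of \eqref{eq_fuller}.

\begin{Lemma}\label{lem_local}
The zero set of $\Xi$ is compact and lies in $\{|\lambda|<1\}$. The zero set of $\Gamma(b)-\Gamma(a)$ in $W$ is compact, and $\mu(\Xi)$ is its algebraic count modulo $2$.
\end{Lemma}
\begin{proof}
At a zero of $\Xi$, set $a=X(y)+\lambda_+$ and $b=X(x)-\lambda_-$. Then $x=\Gamma(a)$ and $y=\Gamma(b)$, so $(p,a),(p,b)\in A$ and
\begin{equation}\label{eq_reduced}
m(a)-b=\lambda_-,\qquad a-m(b)=\lambda_+.
\end{equation}
One of $\lambda_\pm$ vanishes, so $a$ and $b$ have opposite signs by (2). Since $b<a$, we get $(p,a,b)\in W$. Conversely, a solution of \eqref{eq_reduced} in $W\times\bR$ has $m(a)<m(b)$ and gives a zero of $\Xi$.

Define $\varphi=\min\big(m(a)-b,\ a-m(b)\big)$ on $W$. The set $\{\varphi\ge0\}$ is given by
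\[
b\le m(a)\le0\le m(b)\le a,
\]
so it is compact by (2) and (3). Every solution of \eqref{eq_reduced} has $\varphi=0$ and $|\lambda|\le3/4$. If $\Gamma(a)=\Gamma(b)$, then $m(a)=m(b)=0$ and $\varphi\ge1/4$. This proves the compactness statements.

To compute $\mu(\Xi)$, introduce $a,b$ as new variables and eliminate $x,y$. This leaves the system \eqref{eq_reduced}. The difference of its two equations expresses $\lambda$ in terms of $(p,a,b)$, and eliminating $\lambda$ leaves the single equation $\varphi=0$, with $v=\Gamma(b)-\Gamma(a)$. After smoothing, the resulting framed $3$--manifold bounds the compact region $\{\varphi\ge0\}$. Its class in $\pi_3^s$ is therefore zero, and the degree of $v/|v|$ on it counts the zeros of $v$ in $W$.
\end{proof}

Choose a compactly supported function $\zeta:P\to[0,1]$ that equals $1$ near the projection of $\Xi^{-1}(0)$. We define two maps
\[
\Psi^+,\Psi^-:S^2\times\bR\times\bR^8/\Lambda\to\bR^8,
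\]
where $S^2\times\bR$ has coordinates $(p,\lambda)$ and is identified with $\bR^3\setminus\{0\}$. For $\lambda\le0$, both are given by \eqref{eq_fuller} with $g$ replaced by $\id+\exp(\lambda)(g-\id)$. For $\lambda\ge0$, set
\[
\Psi^\pm(z)=\Xi_{\lambda\zeta(z)}(z),\qquad\Psi^\pm(\tau z)=\tau\,\Xi_{\pm\lambda\zeta(z)}(z)\qquad(z\in P),
\]
and use \eqref{eq_fuller} outside $P\cup\tau P$.

A zero of $\Xi_{\pm\lambda\zeta(z)}(z)$ lies over the projection of $\Xi^{-1}(0)$, where $\zeta=1$. So the cut-off creates no new zeros, and there are no zeros for $\lambda\ge1$. For $\lambda\le0$, write $\xi=g-\id$. The zeros then correspond to solutions of
\[
\xi(x)+\xi\big(x+\exp(\lambda)\xi(x)\big)=0.
\]
By admissibility, these lie in a compact subset of $N$ independent of $\lambda$. Since $\xi$ is nowhere zero, there are none when $\lambda$ is at most some $\lambda_0<0$. Thus $\Psi^\pm$ have compact zero sets, on which $v\ne0$.

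Choose the smooth approximations compatibly and transverse also on $\{\lambda=0\}$. This slice cuts the zero manifold of $\Xi$ into two pieces $Z_+$ and $Z_-$. The zero manifold of $\Psi^-$ is obtained from that of $\Psi^+$ by replacing $\tau Z_+$ with a reflected copy of $\tau Z_-$. Cutting and pasting in framed bordism over $S^3$ gives
\begin{equation}\label{eq_sum}
\mu(\Psi^+)+\mu(\Psi^-)=\mu(\Xi).
\end{equation}

\begin{Lemma}\label{lem_plus}
$\mu(\Psi^+)=0$.
\end{Lemma}
\begin{proof}
The map $\Psi^+$ commutes with $\tau$, and $\tau$ acts freely near its zeros. We may therefore take an equivariant transverse approximation, with zero set $Z$. The framing $TZ\oplus\bR^8\cong\bR^3\oplus\bR^8$ is equivariant for the same representation on both copies of $\bR^8$. It descends to an isomorphism $T(Z/\tau)\oplus E\cong\bR^3\oplus E$ for a vector bundle $E$ on $Z/\tau$. Adding a complement of $E$ gives a stable framing of $Z/\tau$. Its pull-back differs from the framing of $Z$ by conjugation with a map to a general linear group, which does not affect the stable homotopy class. Since $v\tau=-v$, Lemma \ref{lem_transfer} applies.
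\end{proof}

\begin{Lemma}\label{lem_minus}
$\mu(\Psi^-)=0$.
\end{Lemma}
\begin{proof}
For $\lambda\ge0$, the first component of $\Psi^-$ is $y-g(x)$ everywhere. Hence we can eliminate $y$ for all $\lambda$. After a change of sign, this gives a map $\eta:S^2\times\bR\times N\to\bR^4$, and $v$ becomes a positive multiple of the nowhere vanishing map $\xi$. When $p=p_0$, or when $x$ is outside a compact set, $\eta$ is the displacement of the second iterate of $\id+\exp(\min(\lambda,0))\xi$.

By admissibility, the map $\eta+\sigma e$ has compact zero set on
\[
S^2\times[\lambda_0,1]\times N\times\{\sigma\ge0\}.
\]
It gives a framed bordism over $S^3$ from the zero manifold of $\eta$ to $J_{\lambda_0}\sqcup J_1$, where $J_\lambda$ is the zero manifold at the indicated value of $\lambda$. These are analogues of the cohorizontal loci in covering spaces used in \cite{BG25,LXZ25}.

On $J_\lambda$ we have $\sigma>0$, and $p\ne p_0$ because $g_{p_0}=T$. Eliminating $\sigma$ exhibits $J_\lambda$ as a normally framed submanifold of $(S^2\setminus\{p_0\})\times N\cong\bR^2\times N$. So $[J_\lambda]$ is even by Lemma \ref{lem_even}. Its inclusion in $S^2\times N$ is homotopic to a map into $\{p_0\}\times N$, where $\xi$ is constant. Hence $v/|v|$ has degree zero on $J_\lambda$.
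\end{proof}

Proposition \ref{prop_parity} now follows from \eqref{eq_sum} and Lemmas \ref{lem_local}, \ref{lem_plus}, \ref{lem_minus}.

\section{Proof of Theorem \ref{thm_local}}\label{sec_sphere}

In this section, we prove that $\phi_k$ is non-trivial, in a form that also applies to closed manifolds.

\begin{Definition}
An isotopy $f_t$ of equivariant homeomorphisms of $\bR^4$ is \emph{controlled} if $f_t(x)-x$ is uniformly bounded and, for each $i$, the function $h_i(f_t(x)-x)$ tends to zero uniformly as $d_i(x)\to\infty$.
\end{Definition}

The inverse of a controlled isotopy is controlled, since each $d_i$ is Lipschitz.

\begin{Theorem}\label{thm_controlled}
There is no controlled isotopy from $\bar\beta$ to a homeomorphism $\psi$ with $|h\circ\psi-h|<k/2$ everywhere.
\end{Theorem}

Suppose for contradiction that $f_t$ is such an isotopy. Fix $R\ge10k$ with $R>2\sup|h\circ f_t-h|$. We will construct a family that violates Proposition \ref{prop_parity}.

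Call an equivariant map $G$ \emph{ascending} if $h(G(x))>h(x)$ for all $x$. Call a family \emph{free} if it is admissible and none of its members has a point of period one or two. Admissible families of ascending maps are free, and they are closed under convex combinations. We will also use the following criterion.

\begin{Lemma}\label{lem_monotone}
Let $G$ be ascending, and let $c:\bR^4\to\bR^4$ be the identity outside $S$. Suppose $G^l(c(S))$ is disjoint from $S+\omega$ for all $l\ge1$ and all $\omega\in\Lambda$ with $h(\omega)\le0$. Then $G\bar c$ has no periodic points.
\end{Lemma}
\begin{proof}
A periodic orbit must visit $S+\Lambda$, because $G$ is ascending. If two consecutive visits are to $S+\omega$ and $S+\omega'$, then $h(\omega')>h(\omega)$. This is impossible along a periodic orbit.
\end{proof}

\subsection{A path of ascending maps}
We define a path $G_r$, $0\le r\le5$, from $T$ to $T_R$. It first collapses $L$ to an arc passing through $U_+$ and $U_-$. It then lifts this arc across $F_-$, and afterwards across $F_+$.

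Let $I_\pm=\{\theta\mid|3\theta\mp3/2|\le\epsilon\}$ and $I=I_+\cup I_-$. Choose a continuous family of functions $\sigma_r:[-1,1]\to[0,R]$, for $2\le r\le4$, such that:
\begin{itemize}
\item $\sigma_r(\pm1)=R$, and $\sigma_4\ge7\epsilon/8$ everywhere;
\item $\sigma_2=0$ and $\sigma_r\le7\epsilon/8$ on $[-5/6,5/6]$;
\item $\sigma_r=\frac{7\epsilon}{8}\min(r-2,1)$ on $I_+$, and $\sigma_r=\frac{7\epsilon}{8}\max(r-3,0)$ on $I_-$.
\end{itemize}
Define
\[
\gamma_r(\theta)=\big(\epsilon/8+\sigma_r(\theta),\ 3\theta,\ 0,\ 0\big).
\]
By Lemma \ref{lem_embedding}, the point $\gamma_r(\theta)$ lies outside $D+\Lambda$ if $\theta\notin I$. If $\theta\in I_\pm$, it lies in $F_\mp$ and in no other translate of $D$. The arcs $\gamma_r(I_+)$ sweep out $F_-$ for $2\le r\le3$, while $\gamma_r(I_-)=\ell$. The arcs $\gamma_r(I_-)$ sweep out $F_+$ for $3\le r\le4$, while $\gamma_r(I_+)\subset\partial D$.

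Put $G_0=T$ and $G_5=T_R$. On $D^{\rm low}$, define
\[
G_1(x)=\big(\max(h(x)+k,\epsilon/8),\ 3\max(-1,\min(\chi(x),1)),\ 0,\ 0\big).
\]
By the Tietze theorem, this extends to an equivariant map such that $G_1-T$ has compact support in $N$ and non-negative height. For $2\le r\le4$, let
\[
E_r=\big((D\setminus L)\cup\gamma_r([-1,1])\big)+\Lambda.
\]
Choose a continuous family $\hat\sigma_r:N\to[0,R]$ that equals $\sigma_r\circ\chi$ on $L$ and $R$ on $E_r$. These prescriptions are compatible, since the closure of $E_r$ meets $L$ only where $|\chi|=1$. Set $G_r=G_1+\hat\sigma_re$ for $2\le r\le4$. Interpolate linearly on $[0,1]$, $[1,2]$ and $[4,5]$.

The family $G_r$ is admissible, and $h\circ G_r\ge h+k$. For $2\le r\le4$, we have
\begin{equation}\label{eq_G}
G_r=\gamma_r\circ\chi\ \text{ on }L,\qquad h\circ G_r\ge h+R\ \text{ on }E_r.
\end{equation}

\begin{Lemma}\label{lem_outer}
If $r\in[0,2]\cup[4,5]$, then $G_r^l(D)$ is disjoint from $S+\omega$ for all $l\ge1$ and all $\omega\in\Lambda$ with $h(\omega)\le0$.
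\end{Lemma}
\begin{proof}
We have $h<h(\omega)+\epsilon$ on $S+\omega$, and $h\ge(l-1)k-\epsilon$ on $G_r^l(D)$. So we may assume $l=1$ and $h(\omega)=0$. If $r\ge4$, then $h\ge\epsilon$ on $G_r(D)$ and we are done.

Let $r\le2$. Points of $D\setminus D^{\rm low}$ are sent above height $1/4$. The set $D^{\rm low}$ is sent into $\bR\times B$, so only $\omega=0$ remains. For $r\le1$, the points with $|\chi|\le2$ are sent into the box of Lemma \ref{lem_embedding}(4). The other points of $D^{\rm low}$ are sent into $\{|n_1|\ge2,\ h\ge-\epsilon\}$, which misses $D$ by Lemma \ref{lem_embedding}(5). For $1\le r\le2$, the images of the points with $|\chi|\le5/6$ do not move, and the images of the other points of $D^{\rm low}$ have $|n_1|\ge5/2$.
\end{proof}

\subsection{A rectangle of maps}
With $\alpha_u$ as in Lemma \ref{lem_alpha}, define
\[
(\beta_t,\beta_t')=
\begin{cases}
(\alpha_{1-2t}\circ\beta,\ \beta^{-1})&\text{if }0\le t\le1/2,\\
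(\id,\ \alpha_{2t-1})&\text{if }1/2\le t\le1.
\end{cases}
\]
Put $c_t=\beta_t\beta_t'=\alpha_{|2t-1|}$, so that $c_0=c_1=\id$. We have $\bar\beta_t\bar\beta_t'=\bar c_t$, because for each $t$ either $\beta_t'$ preserves $S$ or $\beta_t=\id$.

Next we define a correction $w_{r,t}$ whose purpose is to prevent fixed points. Consider the compact set
\[
K=\big\{(r,t,x)\ \big|\ 2\le r\le3,\ 0\le t\le1,\ x\in c_t\gamma_r(I_+),\ \chi(x)\ge0\big\}.
\]
We have $\chi=-4$ on $\gamma_r(I_+)$. The map $c_t$ fixes this arc when $r\in\{2,3\}$ or $t\in\{0,1\}$, and it fixes $\partial D$ and preserves $\inte(D)$. Hence $K\subset(2,3)\times(0,1)\times\inte(D)$. Choose a function $\kappa$ with values in $[0,1]$ and compact support in this open set, with $\kappa=1$ on $K$. For $2\le r\le3$, let $w_{r,t}:D\to D$ keep the coordinates $s,z_1,z_2$ and replace $\chi$ by $\chi-\kappa\max(\chi,0)$. This map is the identity outside $D^+$, so $\bar w_{r,t}$ is defined.

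For $3\le r\le4$, define $w_{r,t}$ in the same way with $(I_+,\chi,D^+)$ replaced by $(I_-,-\chi,D^-)$. For all other $r$, let $w_{r,t}=\id$. We obtain an admissible family
\begin{equation}\label{eq_g}
g_{r,t}=\bar\beta_t'\circ G_r\circ\bar w_{r,t}\circ\bar\beta_t,\qquad(r,t)\in[0,5]\times[0,1].
\end{equation}

\begin{Lemma}\label{lem_boundary}
The family \eqref{eq_g} is free over $([0,2]\cup[4,5])\times[0,1]$. Its restriction to the boundary of $[0,5]\times[0,1]$ extends to a free family over a disk.
\end{Lemma}
\begin{proof}
Cyclically permuting the factors of a composition preserves the existence of periodic points. For $r\notin(2,4)$, it turns $g_{r,t}$ into $G_r\bar c_t$. Since $c_t(S)\subset D$, the first assertion follows from Lemmas \ref{lem_monotone} and \ref{lem_outer}.

For the second, it suffices to deform each side of the rectangle, through free families and relative to its endpoints, to a path of ascending maps. The resulting loop then contracts linearly. The sides $t=1$ and $r=5$ already consist of ascending maps.

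The side $t=0$ is the path $\bar\beta^{-1}G_r\bar\beta$. First deform $G_r$ linearly to the path of translations $T_u$, $k\le u\le R$. Then use the family $f_t^{-1}T_uf_t$, which is admissible because the isotopy is controlled. All these maps are conjugate to ascending maps, so the families are free. The initial point of the path stays equal to $T$, since $f_t$ is equivariant. The final point moves through ascending maps by the choice of $R$, and we append its track to the path. The maps $\psi^{-1}T_u\psi$ are ascending by the assumption on $\psi$. This gives the required deformation.

The side $r=0$ is the loop $T\bar\beta_t'\bar\beta_t$. The map $\bar\beta_t'\bar\beta_t$ is the identity outside $S+\Lambda$. It sends $\cB$ into $D\cup TD$, since $D$ meets $S+\omega$ only for $\omega\in\{0,ke\}$. By Lemma \ref{lem_embedding}(2), the space $D\cup TD$ is homotopy equivalent to a circle. As $\cB$ is simply connected, our loop of maps $\cB\to D\cup TD$ lifts to the contractible universal cover. It therefore contracts relative to $\partial\cB$. Every map $c$ in this contraction satisfies the hypothesis of Lemma \ref{lem_monotone} with $G=T$. So the maps $T\bar c$ contract the side $r=0$ through a free family.
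\end{proof}

Gluing this disk to the rectangle gives an admissible family $\{g_p\}_{p\in S^2}$ with $g_{0,0}=T$. All its points of period at most two occur over $Q=[2,4]\times[0,1]$.

\subsection{The orbits of period two}
We now check the hypotheses of Proposition \ref{prop_parity}. For $p=(r,t)\in Q$ and $\theta\in I$, define
\[
m_p(\theta)=\chi\big(w_pc_t\gamma_r(\theta)\big).
\]
The construction of $w_p$ gives
\begin{equation}\label{eq_sign}
m\le0\ \text{ on }Q\times I_+,\qquad m\ge0\ \text{ on }Q\times I_-.
\end{equation}
Moreover, $|m_p(\theta)|=4$ if $p\in\partial Q$ or $\gamma_r(\theta)\in\partial D$. The next lemma compares $m$ with the equivariant maps.

\begin{Lemma}\label{lem_return}
For $p\in Q$ and $\theta\in I$, the point $\bar w_p\bar c_t\gamma_r(\theta)$ lies in $D\cup T^{-1}D$. It lies in $L$ if and only if $|m_p(\theta)|\le1$, and in that case it equals $w_pc_t\gamma_r(\theta)$.
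\end{Lemma}
\begin{proof}
Assume $r\le3$; the other case is obtained by exchanging signs. Since $\gamma_r(\theta)$ lies in no other translate of $D$, the point $y=\bar c_t\gamma_r(\theta)$ equals $c_t\gamma_r(\theta)\in D$. We have $\bar w_p(y)=w_p(y)$ unless $y$ lies in $TD^+$ or $T^{-1}D^+$.

The first possibility does not occur. Indeed, $D\cap TD^+=C_-$ is contained in $U_-$ and is disjoint from $F_+\cup F_-$. If $\gamma_r(\theta)\notin S$, then $y=\gamma_r(\theta)\in F_+\cup F_-$. Otherwise $\gamma_r(\theta)\in F_-\cap S$, and $y\notin U_-$ by Lemma \ref{lem_alpha}(2).

If $y\in T^{-1}D^+$, then $\chi(y)<-1$ by Lemma \ref{lem_embedding}(2), so $m_p(\theta)<-1$. In this case $\bar w_p(y)$ lies in $T^{-1}D$, which is disjoint from $L$.
\end{proof}

Define
\begin{gather*}
O=\{(p,x)\in\inte(Q)\times\inte(D)\mid\bar w_p\bar\beta_t(x)\in\inte(L)\},\\
X_p=\chi\circ\bar w_p\circ\bar\beta_t,\qquad\Gamma_p=\bar\beta_t'\circ\gamma_r.
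\end{gather*}
We extend $\Gamma_p$ to $\bR$ by its values at $\pm1$. The set $O$ is disjoint from its other translates because $L$ is. By \eqref{eq_G}, we have $g_p=\Gamma_pX_p$ on $O_p$.

For $\theta\notin I$, the point $\Gamma_p(\theta)$ is outside $D$. Since $\beta_t'$, $c_t$ and $w_p$ preserve $\inte(D)$, Lemma \ref{lem_return} shows that the set $A$ of Proposition \ref{prop_parity} is
\[
A=\{(p,\theta)\in Q\times I\mid|m_p(\theta)|<1\},
\]
and that $X\Gamma=m$ on $A$. Condition (2) of the proposition follows from \eqref{eq_sign}, and Condition (3) follows from the compactness of $Q\times I$. The remaining hypotheses are supplied by the following lemma.

\begin{Lemma}\label{lem_orbits}
If $p\in Q$ and $g_p^2(x)=x$, then $g_p(x)\ne x$, and a $\Lambda$--translate of $\{x,g_p(x)\}$ is contained in $O_p$.
\end{Lemma}
\begin{proof}
The map $\Phi=\bar w_p\bar c_tG_r$ exchanges the points $z=\bar w_p\bar\beta_t(x)$ and $z'=\bar w_p\bar\beta_t(g_p(x))$. Each of $\bar w_p$ and $\bar c_t$ changes the height by at most $k+2\epsilon$. Since $R\ge10k$, \eqref{eq_G} implies that neither $z$ nor $z'$ lies in $E_r$.

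The map $\bar w_p\bar c_t$ sends $D+\Lambda$ into itself and is the identity elsewhere. If both $z$ and $z'$ were outside $D+\Lambda$, the ascending map $G_r$ would exchange them, which is impossible. After a translation, and after exchanging the two points if necessary, we may therefore assume $z\in L$.

Let $\theta=\chi(z)$. If $\theta\notin I$, then $z'=\gamma_r(\theta)\in E_r$, a contradiction. So $\theta\in I$, and $z'\in D\cup T^{-1}D$ by Lemma \ref{lem_return}. As $z'\notin E_r$, it lies in $L\cup T^{-1}L$. If $z'\in T^{-1}L$, the same argument gives $z\in T^{-1}L\cup T^{-2}L$, which is false. Hence $z'\in L$ and $\theta'=\chi(z')\in I$, with
\[
m_p(\theta)=\theta',\qquad m_p(\theta')=\theta.
\]
By \eqref{eq_sign}, the numbers $\theta$ and $\theta'$ have opposite signs, so $g_p(x)\ne x$. Finally, $(p,\theta)$ and $(p,\theta')$ belong to $A$. Thus $g_p(x)=\Gamma_p(\theta)$ and $x=\Gamma_p(\theta')$ lie in $O_p$.
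\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_controlled}]
We count the solutions of $\Gamma_p(a)=\Gamma_p(b)$ in $Q\times I_+\times I_-$. On $I$ we have $\Gamma_p=\beta_t'\gamma_r$ and $m_p=\chi w_p\beta_t\Gamma_p$. By \eqref{eq_sign}, every solution has $m_p(a)=m_p(b)=0$, so it belongs to the manifold $W$ of Proposition \ref{prop_parity}.

There are no solutions for $t\le1/2$, since $\Gamma_p=\beta^{-1}\gamma_r$ is then injective. There are none for $r\ge3$, since $m_p=-4$ on $I_+$. For $2\le r\le3$ and $1/2\le t\le1$, the equation reads
\[
\alpha_{2t-1}(\gamma_r(a))=\gamma_r(b).
\]
Here $(r,a)$ parametrizes $F_-$ and $b$ parametrizes $\ell$. By Lemma \ref{lem_alpha}(3), the algebraic number of solutions is $\pm1$. This contradicts Proposition \ref{prop_parity}.
\end{proof}

\subsection{Independence}
The group $\pi_0\Diff(V,\partial)$ is abelian, since any two classes have representatives supported in disjoint parallel tubes. By Lemma \ref{lem_order}, sending the $i$th generator to $\phi_{10^i}$ for $i\ge1$ defines a homomorphism
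\begin{equation}\label{eq_hom}
\bZ_2^\infty\to\pi_0\Diff(V,\partial).
\end{equation}
For $f\in\Diff(V,\partial)$, let $\tilde f$ be the equivariant lift of $f$ to $\bR^4$ that is the identity outside the preimage of $V$.

\begin{Corollary}\label{cor_independent}
If $f$ is a non-empty product of distinct diffeomorphisms $\phi_{10^i}$, in increasing order of $i$, then there is no controlled isotopy from $\tilde f$ to the identity.
\end{Corollary}
\begin{proof}
Write $f=f'\phi_k$, where $k=10^l$ is the largest index. Such an isotopy would give a controlled isotopy from $\tilde\phi_k=\bar\beta$ to $(\tilde f')^{-1}$. The latter changes heights by at most $\sum_{1\le i<l}(10^i+1)<k/2$, contradicting Theorem \ref{thm_controlled}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
Take $\Lambda'=0$. A topological isotopy of $V$ relative to the boundary lifts and extends by the identity to a controlled isotopy. By Corollary \ref{cor_independent}, the composition of \eqref{eq_hom} with the map to $\pi_0\Homeo(V,\partial)$ is injective.
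\end{proof}

\section{The case of closed manifolds}\label{sec_closed}

This section deduces Theorem \ref{thm_main} and Corollary \ref{cor_main}. Give $M=M_1\times\dots\times M_q$ the product metric. For each $i$, choose a non-trivial element $a_i\in\pi_1M_i$ that is not a proper power.

\subsection{Coordinates on the universal cover}

\begin{Lemma}\label{lem_fermi}
There is a Lipschitz diffeomorphism $(h_i,\nu_i):\widetilde M_i\to\bR\times\bR^{\dim M_i-1}$ that takes $a_i$ to the unit translation of the first factor, such that $|dh_i|\to0$ uniformly as $|\nu_i|\to\infty$.
\end{Lemma}
\begin{proof}
This is clear for a circle. Otherwise, the sectional curvatures lie in $[-b^2,-a^2]$ for some $a,b>0$. Parametrize the axis $c$ of $a_i$ with constant speed so that $a_ic(t)=c(t+1)$. Since $M_i$ is orientable, its normal bundle has an $a_i$--invariant orthonormal framing. Let $(h_i,\nu_i)$ be the inverse of the normal exponential map in this framing.

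A unit tangent vector at distance $r>0$ from the axis is the value $J(r)$ of a Jacobi field along a unit speed normal geodesic, with $J(0)$ tangent and $J'(0)$ normal to the axis. The inequality $|J|''\ge a^2|J|$ gives $|J(0)|\le1/\cosh(ar)$. Thus $|dh_i|$ decays exponentially in $r=|\nu_i|$.

Write $J$ as the sum of a Jacobi field vanishing at $0$ and one vanishing at $r$. The Rauch and Hessian comparison theorems give
\[
r|J'(0)|\le1+br\coth(br)\,|J(0)|.
\]
The derivative of $\nu_i$ differs from $rJ'(0)$ by a term of size $O(r|J(0)|)$, which comes from the covariant derivative of the framing. Hence $|d\nu_i|$ is bounded.
\end{proof}

Let $\Lambda=\langle a_1\rangle\times\dots\times\langle a_q\rangle$, $e=(a_1,\dots,a_q)$ and $N=\widetilde M/\Lambda$. Identify $\widetilde M$ with $\bR^4$ using $h=h_1$ as the height. The other three coordinates are $C(h_i-h_1)$ for $i\ge2$ and the components of $C\nu_i$ for all $i$, where $C$ is a large constant. With $d_i=|\nu_i|$, we are in the setting of Sections \ref{subsec_notation} and \ref{subsec_admissible}.

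By general position, after changing the coordinates by a small compactly supported diffeomorphism of $N$, the core circle of $V$ projects to an embedded circle in $M$. For large $C$, the projection then embeds $V$ in $M$. This change does not affect the estimates in Lemma \ref{lem_fermi}. Consequently, every $\Lambda$--equivariant isotopy of $\widetilde M$ that stays within bounded Riemannian distance of the identity is controlled.

\subsection{Lifting isotopies}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\mathcal A$ be the image of \eqref{eq_hom} in $\pi_0\Diff(M)$ under extension by the identity. Its elements are homotopic to the identity by Lemma \ref{lem_order}. Let $f$ be as in Corollary \ref{cor_independent}, and suppose its extension $f_M$ is topologically isotopic to the identity. We derive a contradiction.

Let $\tilde f_M$ be the lift of $f_M$ to $\widetilde M$ that is the identity outside the preimage of $V\subset M$. Lift the isotopy starting at the identity. The lifted isotopy commutes with $\pi_1M$, so it has bounded displacement. Its endpoint differs from $\tilde f_M$ by a central element of $\pi_1M$. The center is generated by the circle factors, so after composing with loops of rotations of these factors, we may assume that the endpoint is $\tilde f_M$.

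The components of the preimage of $V\subset M$ are the sets $\gamma(\bR\times B)$ for $\gamma\in\pi_1M$. They form a locally finite family. On those with $\gamma\in\Lambda$, the maps $\tilde f_M$ and $\tilde f$ agree. We claim that $\Lambda$ permutes the others freely. Suppose $\gamma e^l\gamma^{-1}\in\Lambda$ for some $l\ne0$. Then in each negatively curved factor, the component of $\gamma$ preserves the axis of $a_i$. The stabilizer of this axis is $\langle a_i\rangle$, so $\gamma\in\Lambda$, proving the claim.

Choose one component from each of these free orbits, and identify it with $\bR\times B$ by a deck transformation. On it, $\tilde f_M$ is a homeomorphism $F$ of bounded displacement, which we extend by the identity to $\bR\times\bR^3$. The Alexander isotopy
\[
F_u(x)=uF(x/u)\quad(0<u\le1),\qquad F_0=\id,
\]
is supported in $\bR\times B$ and has uniformly bounded displacement. Carry it out on all the chosen components, and extend it $\Lambda$--equivariantly. Deck transformations are isometries and $V$ is compact, so this gives an isotopy of bounded Riemannian displacement from $\tilde f_M$ to $\tilde f$.

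Together, the two isotopies form a controlled isotopy from the identity to $\tilde f$. This contradicts Corollary \ref{cor_independent}. Hence $\bZ_2^\infty\to\pi_0\Homeo(M)$ is injective.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
By the theorem of Mann--Su \cite{MS}, there is a bound on the rank of an elementary abelian $2$--group acting effectively by homeomorphisms on a given closed manifold. Thus the finite subgroups of $\mathcal A$ of large rank are not realizable in either category. Since $\mathcal A$ is infinite, it meets every finite index subgroup of either mapping class group non-trivially.

If no $M_i$ is a circle, then $M$ is aspherical and $\pi_1M$ has trivial center. By a theorem of Borel \cite{CR}, a finite group acting effectively on such a manifold injects into $\Out(\pi_1M)$. So a homeomorphism of finite order that is homotopic to the identity is the identity. By Theorem \ref{thm_main}, it cannot represent a non-trivial element of $\mathcal A$.
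\end{proof}

\begin{thebibliography}{LXZ26}

\bibitem[AB25]{AB} M. Arabadji and R. \.{I}. Baykur, \emph{Nielsen realization in dimension four and projective twists}, Adv. Math. \textbf{463} (2025).

\bibitem[BG19]{BG19} R. Budney and D. Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

\bibitem[BG25]{BG25} R. Budney and D. Gabai, \emph{On the automorphism groups of hyperbolic manifolds}, Int. Math. Res. Not. (2025), no. 7, rnaf083.

\bibitem[BK23]{BK} D. Baraglia and H. Konno, \emph{A note on the Nielsen realization problem for K3 surfaces}, Proc. Amer. Math. Soc. \textbf{151} (2023).

\bibitem[CR72]{CR} P. E. Conner and F. Raymond, \emph{Manifolds with few periodic homeomorphisms}, Lecture Notes in Math. \textbf{299}, Springer, 1972.

\bibitem[Dol74]{Dold} A. Dold, \emph{The fixed point index of fibre-preserving maps}, Invent. Math. \textbf{25} (1974).

\bibitem[FJ89]{FJ} F. T. Farrell and L. E. Jones, \emph{A topological analogue of Mostow's rigidity theorem}, J. Amer. Math. Soc. \textbf{2} (1989).

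\bibitem[FL24]{FL} B. Farb and E. Looijenga, \emph{The Nielsen realization problem for K3 surfaces}, J. Differential Geom. \textbf{127} (2024).

\bibitem[GGH25]{GGH} D. Gabai, D. Gay, and D. Hartman, \emph{Pseudo-isotopy and diffeomorphisms of the 4-sphere I: loops of spheres}, preprint, 2025.

\bibitem[GH25]{GH} D. Gay and D. Hartman, \emph{Relations amongst twists along Montesinos twins in the 4-sphere}, Algebr. Geom. Topol. \textbf{25} (2025).

\bibitem[GMT03]{GMT} D. Gabai, G. R. Meyerhoff, and N. Thurston, \emph{Homotopy hyperbolic 3-manifolds are hyperbolic}, Ann. of Math. \textbf{157} (2003).

\bibitem[Hat78]{Hat} A. Hatcher, \emph{Concordance spaces, higher simple-homotopy theory, and applications}, Proc. Sympos. Pure Math. \textbf{32}, Part 1, Amer. Math. Soc., 1978.

\bibitem[HS76]{HS} W. C. Hsiang and R. W. Sharpe, \emph{Parametrized surgery and isotopy}, Pacific J. Math. \textbf{67} (1976).

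\bibitem[Ker83]{Ker} S. Kerckhoff, \emph{The Nielsen realization problem}, Ann. of Math. \textbf{117} (1983).

\bibitem[Kon24]{Kon} H. Konno, \emph{Dehn twists and the Nielsen realization problem for spin 4-manifolds}, Algebr. Geom. Topol. \textbf{24} (2024).

\bibitem[KP72]{KP} D. S. Kahn and S. B. Priddy, \emph{Applications of the transfer to stable homotopy theory}, Bull. Amer. Math. Soc. \textbf{78} (1972).

\bibitem[KPT26]{KPT} S. Kang, J. Park, and M. Taniguchi, \emph{Exotic diffeomorphisms and psc metrics on the 4-sphere}, arXiv:2611.37808.

\bibitem[KW10]{KW} J. R. Klein and B. Williams, \emph{Homotopical intersection theory, II: equivariance}, Math. Z. \textbf{264} (2010).

\bibitem[Liu63]{Liu} A. Liulevicius, \emph{A theorem in homological algebra and stable homotopy of projective spaces}, Trans. Amer. Math. Soc. \textbf{109} (1963).

\bibitem[LXZ25]{LXZ25} J. Lin, Y. Xie, and B. Zhang, \emph{On the mapping class groups of 4-manifolds with 1-handles}, preprint, 2025.

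\bibitem[LXZ26]{LXZ26} J. Lin, Y. Xie, and B. Zhang, \emph{Pseudo-isotopies of 3-manifolds with infinite fundamental groups}, arXiv:2602.09454.

\bibitem[MS63]{MS} L. N. Mann and J. C. Su, \emph{Actions of elementary $p$-groups on manifolds}, Trans. Amer. Math. Soc. \textbf{106} (1963).

\bibitem[Niu26]{Niu} W. Niu, \emph{Mapping class groups of negatively curved four-manifolds}, arXiv:2609.24562.

\bibitem[RS77]{RS} F. Raymond and L. L. Scott, \emph{Failure of Nielsen's theorem in higher dimensions}, Arch. Math. \textbf{29} (1977).

\bibitem[Tod62]{Toda} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Studies \textbf{49}, Princeton Univ. Press, 1962.

\bibitem[Wat20]{Wat} T. Watanabe, \emph{Theta-graph and diffeomorphisms of some 4-manifolds}, arXiv:2005.09545.

\end{thebibliography}

\end{document}
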